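\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{qu}{Question}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\EL}{E}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\diag}{diag}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ext}{{\textstyle\bigwedge^2}}

\begin{document}

\title{Non-commutators in simple algebraic groups and Lie algebras}
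\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every element of a finite simple group, or of a simple Chevalley group over an infinite field, is a commutator, and every matrix of trace zero over a field is an additive commutator. We prove that both phenomena fail for non-split forms. For each $n\geq 2$, the simple groups $\PSL_n(D)$, with $D$ a finite-dimensional division algebra, have arbitrarily large commutator width. In every degree which is not squarefree, some central division algebra contains an element of reduced trace zero which is not an additive commutator. This solves a problem of Amitsur and Rowen, and gives finite-dimensional simple Lie algebras in which not every element is a bracket. We also find a simple linear group of infinite commutator width. This last example uses a version of Gismatullin's parity count for translations of colored trees.
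\end{abstract}

\maketitle

\section{Introduction}

Every element of a nonabelian simple group $S$ is a product of commutators. The least number of factors which suffices for all elements is the \emph{commutator width} of $S$; it may be infinite. Ore's conjecture, now a theorem \cite{lost}, says that the width is $1$ when $S$ is finite. The same holds for simple Chevalley groups over infinite fields \cite{eg}. There are parallel additive results: a matrix of trace zero over a field has the form $ab-ba$ \cite{am}, and every element of a split simple Lie algebra of characteristic zero is a bracket \cite{brown}.

We are concerned with the same problem for non-split forms over arbitrary fields, and we show that it has a negative solution both for groups and for Lie algebras. One of our examples uses the count in the following estimate of Gismatullin. The \emph{type} of a translation of a colored tree is the cyclic sequence of colors read along one period of its axis.

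\begin{lem}{\cite[Section 3]{gis}}
Let a translation of a colored tree be a product of $K$ color-preserving rotations. Fix a color, and list the gaps between its consecutive occurrences in the type. Then at most $4K-6$ numbers have odd multiplicity in this list.
\end{lem}

In \cite{gis} this is used to show that many of Tits' simple groups of tree automorphisms are not boundedly simple. (A group is \emph{$N$-boundedly simple} if, for each $g\neq 1$, all its elements are products of at most $N$ conjugates of $g^{\pm 1}$.) The point is that cancellation removes entries in pairs, so a count modulo $2$ changes by a bounded amount under multiplication. Such a count also bounds the number of commutators from below. It can be carried out, with almost no change, in a group of matrices.

\begin{thm}{\bf \ref{thm:lin}}
There is a field $\Omega$ of characteristic $2$ such that $\SL_2(\Omega)$ has a simple subgroup of infinite commutator width.
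\end{thm}

That subgroup is defined by an infinite-dimensional space of parameters. To reach algebraic groups, we use instead the rank of an alternating matrix over $\F_p$, and allow errors of bounded rank. For a central division algebra $D$ over $F$, let $\PSL_n(D)$ be the quotient of the elementary group $\EL_n(D)$ by its center. This is the simple group which Tits' theorem \cite{tits} attaches to the algebraic $F$-group $\mathbf{SL}_{n,D}$, of $F$-rank $n-1$. Put $C_n=(n-1)(n+2)$.

\begin{thm}{\bf \ref{thm:group}}
Let $k$ be a field, $p$ a prime and $r\geq 2$. There is a central division algebra $D$ of degree $p^r$ over a finitely generated extension of $k$ such that, for every $n\geq 2$, the commutator width of $\PSL_n(D)$ is greater than $(r-1)/4C_n$.
\end{thm}

Thus Ore's conjecture does not extend to isotropic simple algebraic groups, in any characteristic or any relative rank. We obtain similar bounds for the constant of bounded simplicity, and for every word whose exponent sums are divisible by $p$. In contrast, four values of any nontrivial word suffice for the noncentral elements of a split simply connected group over an infinite field \cite{hls}.

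The invariant behind this theorem also restricts the maximal subfields of $D$, and this settles the additive problem. Amitsur and Rowen \cite{ar} proved that an element of reduced trace zero in a central simple algebra is a sum of two additive commutators, and left open whether one is enough. The problem is recorded as open in the recent survey \cite{bm}.

\begin{thm}{\bf \ref{thm:add}}
Let $k$ be a field and let $d$ be a positive integer which is not squarefree. There is a central division algebra $D$ of degree $d$ over a finitely generated extension of $k$, and an element $c\in D$ of reduced trace zero, such that $c\neq ab-ba$ for all $a,b\in D$.
\end{thm}

If the characteristic does not divide $d$, then the elements of reduced trace zero form a simple Lie algebra of dimension $d^2-1$, in which $c$ is not a bracket. Bergman and Nahlus \cite{bn} showed that two brackets suffice in every finite-dimensional simple Lie algebra over an infinite field of characteristic other than $2$ and $3$. So their bound is sharp, as is that of Amitsur and Rowen. Simple Lie algebras which need more than one bracket were found in \cite{dkr}, but they are infinite-dimensional.

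In degree $4$ the example can be written down (Theorem \ref{thm:four}):
\begin{quote}
In the algebra over $\Q(i)(a,b,s,t)$ defined by $x^4=a$, $y^4=b$ and $xy=iyx$, the element $sx^2+ty^2+st\,x^2y^2$ has reduced trace zero and is not an additive commutator.
\end{quote}

Simple groups of infinite commutator width were constructed by Barge and Ghys \cite{bg}, Muranov \cite{mur}, and Caprace and Fujiwara \cite{cf}. These groups are not linear. For division algebras, Kursov \cite{kur} showed that a product of multiplicative commutators need not be a commutator. Commutators in $\GL_n(D)$ are studied in \cite{egg}, and Gvozdevsky \cite{gv} bounds the commutator length there, from both sides, in terms of that in $D^*$. Our Lemma \ref{lem:det} is a variant of his lower estimate.

The objects that we use are not new. The group in Theorem \ref{thm:lin} is one of the rank one groups of mixed type of Tits and Timmesfeld (see \cite{tim}). The algebras are generic abelian crossed products in the sense of Amitsur and Saltman \cite{as}, built from group extensions as in \cite{ros}. The exterior square in Proposition \ref{prop:phi} is familiar from the computation of $SK_1$ of valued division algebras (see \cite{tw}). Section 4 needs only the simplest consequence of that proposition, which is a form of the nondegeneracy condition of \cite{as}.

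Our arguments leave the following two points undecided.

\begin{qu}
Is every element of reduced trace zero an additive commutator when the degree is squarefree? Can $\PSL_n(D)$ have infinite commutator width for a single finite-dimensional $D$?
\end{qu}

\section{Notation and Valued Division Algebras}

In a group, $[a,b]=aba^{-1}b^{-1}$. Additive commutators are always written out. We use the following standard facts about a central division algebra $D$ of degree $d$ over $F$ (see \cite{draxl}). Every maximal subfield has degree $d$ over $F$. The reduced trace satisfies $\Trd(ab)=\Trd(ba)$. If $D=\bigoplus_{g\in G}Lx_g$ is a crossed product of a Galois extension $L/F$, with $G$ written additively and $x_0=1$, then
\begin{equation}\label{eq:trd}
\Trd\Big(\sum_g \ell_gx_g\Big)=\Tr_{L/F}(\ell_0).
\end{equation}
The group $\EL_n(D)$ is generated by the elementary matrices $e_{ij}(a)$. For $n\geq2$ its center consists of scalar matrices over $F$. When $D$ is infinite, $\PSL_n(D)$ is simple, by a theorem of Dieudonn\'e.

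If $v$ is a valuation on $D$ and $K\subseteq D$ is a division subring, then $\overline K$ denotes the residue division ring of $K$, and $\Gamma_K=v(K^*)$. For $K'\subseteq K$ we have the \emph{fundamental inequality} (see \cite{tw})
\[ [\overline K:\overline{K'}]\,[\Gamma_K:\Gamma_{K'}]\leq [K:K']. \]

Fix a nontrivial finite abelian group $G$ and an epimorphism $\Z^r\to G$, where $r\geq 2$. Let $\Gamma_0$ be its kernel. We order $\Z^r$ lexicographically.

\begin{definition}\label{def:frame}
A \emph{$G$-frame} is a graded ring $A=\bigoplus_{\gamma\in\Z^r}Ex_\gamma$, where $E$ is an infinite field, $x_0=1$ and each $x_\gamma$ is invertible, such that
\begin{itemize}
\item[(1)] $x_\gamma$ centralizes $E$ if and only if $\gamma\in\Gamma_0$,
\item[(2)] the subring $B=\bigoplus_{\gamma\in\Gamma_0}Ex_\gamma$ is commutative.
\end{itemize}
\end{definition}

For a nonzero $a\in A$, let $\ini(a)$ be its homogeneous component of lowest degree, and let $v(a)$ be that degree. Then $\ini(ab)=\ini(a)\ini(b)$, so $A$ has no zero divisors.

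Conjugation by homogeneous elements gives an action of $G$ on $B$, which preserves degrees and is faithful on $E$. The fixed ring $B^G$ is graded and central in $A$. Inverting its nonzero elements turns $B^G\subseteq B\subseteq A$ into rings $F\subseteq L\subseteq D$. Here $F$ is a field and $L$ is a domain integral over $F$. So $L$ is a field, Galois over $F$ with group $G$. Choosing one $x_\gamma$ for each coset of $\Gamma_0$, we get a crossed product $D=\bigoplus_{g\in G}Lx_g$. It has no zero divisors, so it is a central division algebra of degree $|G|$ over $F$. We call $D$ the \emph{algebra of the frame}.

The maps $\ini$ and $v$ extend to homomorphisms on $D^*$. The extension of $v$ is a valuation with value group $\Z^r$ and residue field $E$, and the residue of an element $a$ of value $0$ is $\ini(a)$. Note that $\Gamma_L=\Gamma_0$. By the \emph{color} $\kappa(a)$ of $a\in D^*$ we mean the image of $v(a)$ in $G$.

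\begin{lemma}\label{lem:sub}
Let $D$ be the algebra of a $G$-frame and let $K$ be a maximal subfield of $D$. Then $E^G\subseteq\overline K$ and $\Gamma_0\subseteq\Gamma_K$, and
\[ [\overline K:E^G]\,[\Gamma_K:\Gamma_0]=|G|. \]
\end{lemma}
\begin{proof}
Clearly $\overline F\subseteq E^G$ and $\Gamma_F\subseteq\Gamma_0$. Two applications of the fundamental inequality give
\begin{align*}
|G|^2=[D:K]\,[K:F]&\geq [E:\overline K]\,[\Z^r:\Gamma_K]\cdot[\overline K:\overline F]\,[\Gamma_K:\Gamma_F]\\
&=[E:\overline F]\,[\Z^r:\Gamma_F]\geq |G|^2.
\end{align*}
Hence each inequality used is an equality. So $\overline F=E^G$, $\Gamma_F=\Gamma_0$ and $[\overline K:\overline F]\,[\Gamma_K:\Gamma_F]=[K:F]=|G|$.
\end{proof}

We now describe our main example. Let $\Phi$ be the free group on $x_1,\ldots,x_r$, and let $N$ be the kernel of $\Phi\to\Z^r\to G$. Put
\[ \Pi=\Phi/[N,N],\qquad P=N/[N,N],\qquad M=[\Phi,\Phi]/[N,N]. \]
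The groups $M\leq P$ are free abelian of finite rank, and $\Pi/M=\Z^r$. Given a field $k$, let $E$ be the field of fractions of the group ring $k[M]$. The action of $\Pi$ on $k[M]$ extends to $E$. So $A=E\otimes_{k[M]}k[\Pi]$ is a $\Z^r$-graded ring, whose nonzero homogeneous elements form the group $E^*\Pi$.

\begin{lemma}\label{lem:gen}
The ring $A$ is a $G$-frame.
\end{lemma}
\begin{proof}
The subring $B$ is generated by $E$ and $P$, so it is commutative. It remains to see that $G$ acts faithfully on $M$; this also shows that $M\neq 1$, so that $E$ is infinite. The module $P$ is the first homology of the Cayley graph of $G$. The exact sequence
\[ 0\to P\to \Z[G]^r\to\Z[G]\to\Z\to 0 \]
gives $P\otimes\Q\cong\Q\oplus\Q[G]^{r-1}$, so $G$ is faithful on $P$. It acts trivially on $P/M$. An element of $G$ which is trivial on $M$ is therefore unipotent on $P$. Having finite order, it is trivial.
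\end{proof}

We call the algebra of this frame the \emph{generic algebra} of $G$ over $k$. Its center lies between $k$ and the field of fractions of $k[P]$, so it is finitely generated over $k$.

Finally, we need a quantitative form of the Dieudonn\'e determinant. Let $D$ be any division ring. By the Bruhat decomposition, each $g\in\GL_n(D)$ can be written as $u\mu u'$, where $u,u'$ are upper unitriangular and $\mu$ is a monomial matrix determined by $g$. Let $\mu_i$ be the nonzero entry in row $i$ of $\mu$, and put
\[ \Delta(g)=\mu_1\mu_2\cdots\mu_n\in D^*. \]
Write $a\sim_m b$ if $ab^{-1}$ is, up to sign, a product of at most $m$ commutators in $D^*$. This relation is symmetric and is preserved by multiplication on either side. Also $a\sim_m b\sim_l c$ implies $a\sim_{m+l}c$.

\begin{lemma}\label{lem:det}
For all $g,h\in\GL_n(D)$ we have $\Delta(gh)\sim_{C_n/2}\Delta(g)\Delta(h)$. Moreover, $\Delta(g)\in\pm[D^*,D^*]$ for $g\in\EL_n(D)$.
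\end{lemma}
\begin{proof}
Let $h=u\mu u'$. We multiply $h$ on the left by matrices of three kinds.

An upper unitriangular matrix does not change $\Delta(h)$.

A matrix $\diag(d_1,\ldots,d_n)$ replaces $\Delta(h)$ by $d_1\mu_1\cdots d_n\mu_n$. Moving each $d_{i+1}$ past $\mu_1\cdots\mu_i$, we see that this is $\sim_{n-1}d_1\cdots d_n\Delta(h)$.

Let $s$ be the matrix of the transposition $(i,i+1)$. We show that $\Delta(sh)\sim_1\Delta(h)$. Write $u=u_0e_{i,i+1}(c)$, where the $(i,i+1)$ entry of $u_0$ is zero. Then $su_0s$ is upper unitriangular, so $sh$ and $se_{i,i+1}(c)\mu$ have the same monomial part. If $\mu^{-1}e_{i,i+1}(c)\mu$ is upper triangular, this part is $s\mu$, and the factors $\mu_i$, $\mu_{i+1}$ are interchanged. Otherwise $c\neq0$ and $\mu^{-1}e_{i+1,i}(c^{-1})\mu$ is upper triangular. The identity
\[
\begin{pmatrix}0&1\\1&c\end{pmatrix}=
\begin{pmatrix}1&c^{-1}\\0&1\end{pmatrix}
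\begin{pmatrix}-c^{-1}&0\\0&c\end{pmatrix}
\begin{pmatrix}1&0\\c^{-1}&1\end{pmatrix}
\]
then shows that $\mu_i\mu_{i+1}$ is replaced by $-c^{-1}\mu_ic\,\mu_{i+1}$. In both cases $\Delta(sh)\sim_1\Delta(h)$.

The monomial part of $g$ is a diagonal matrix, whose entries have product $\Delta(g)$, times at most $\binom n2$ matrices $s$. Since $\binom n2+n-1=C_n/2$, the first assertion follows. For the second, note that elementary matrices are products of upper unitriangular matrices and permutation matrices, on which $\Delta=1$.
\end{proof}

\section{Commutator width of simple linear groups}

We first isolate the counting argument. A \emph{size} on an abelian group $W$ is a function $\|\cdot\|\colon W\to[0,\infty)$ with $\|0\|=0$, $\|-\alpha\|=\|\alpha\|$ and $\|\alpha+\beta\|\leq\|\alpha\|+\|\beta\|$. A map $\psi$ from a group $S$ to $W$ has \emph{defect at most $C$} if $\psi(1)=0$ and
\[ \|\psi(gh)-\psi(g)-\psi(h)\|\leq C\qquad\text{for all }g,h\in S. \]

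\begin{lemma}\label{lem:count}
Suppose that $\psi\colon S\to W$ has defect at most $C$. Let $z\in S$ and $m\geq1$.
\begin{itemize}
\item[(1)] If $z$ is a product of $m$ commutators, then $\|\psi(z)\|\leq(4m-1)C$.
\item[(2)] Let $X\subseteq S$ satisfy $\psi(gx)=\psi(g)$ for all $g\in S$ and $x\in X$. If $z$ is a product of $m$ conjugates of elements of $X$, then $\|\psi(z)\|\leq(2m-1)C$.
\item[(3)] Assume that $pW=0$. Let $w$ be a group word of length $l$ whose exponent sums are all divisible by $p$. If $z$ is a product of $m$ values of $w^{\pm1}$, then $\|\psi(z)\|\leq 2lmC$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\|\psi(gh)-\psi(hg)\|\leq2C$ and $[g,h]\cdot hg=gh$, so $\|\psi([g,h])\|\leq3C$. Similarly, $gxg^{-1}\cdot g=gx$ gives $\|\psi(gxg^{-1})\|\leq C$. Multiplying $m$ factors adds an error of size at most $(m-1)C$. This proves (1) and (2).

In (3), $z$ is a product of $lm$ letters $g_j^{\varepsilon_j}$ with $\sum_j\varepsilon_j\psi(g_j)=0$. Each multiplication contributes an error of size at most $C$. So does each inversion, since $\|\psi(g^{-1})+\psi(g)\|\leq C$.
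\end{proof}

\begin{definition}
For a finite sequence $\tau=(i_1,\ldots,i_m)$ of positive integers, let $O(\tau)$ be the number of integers which have odd multiplicity in $\tau$.
\end{definition}

This is the count of \cite{gis}. We apply it to products of the matrices $h(a)=\diag(a,a^{-1})$. On the generalized tree of a valuation $v$, the matrix $h(a)$ translates the standard axis by $2v(a)$. In the products below, $\tau$ lists the lengths of the successive steps, and so it plays the role of the list of gaps. The proofs do not need the tree itself.

\begin{theorem}\label{thm:lin}
Let $\Omega=\F_2(t_1,t_2,\ldots)$, let $\Omega^2$ be its subfield of squares, and let $V=\Omega^2+\sum_i\Omega^2t_i$. The subgroup $S$ of $\SL_2(\Omega)$ generated by $e_{12}(V)$ and $e_{21}(V)$ is simple and has infinite commutator width.
\end{theorem}
\begin{proof}
The additive group $V$ is stable under multiplication by squares, so it contains $a^{-1}=a/a^2$ for each nonzero $a\in V$. Put $x(a)=e_{12}(a)$, $X=x(V)$ and $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $T$ be the group generated by all $h(a)$ with $a\in V\setminus\{0\}$. For $a,b\neq 0$ we have
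\begin{equation}\label{eq:sl2}
h(b)x(a)h(b)^{-1}=x(b^2a),\qquad sx(a)s=x(a^{-1})h(a^{-1})sx(a^{-1}).
\end{equation}
Since $sx(a)s=e_{21}(a)$, the second identity shows that $S$ contains $s$, and then that it contains $T$. The two identities also show that $XT\cup XTsX$ is a group. Hence it equals $S$.

The group $S$ acts faithfully and doubly transitively on the subset $V\cup\{\infty\}$ of the projective line. The stabilizer of $\infty$ is $XT$. It has the abelian normal subgroup $X$, whose conjugates generate $S$. Also $[h(t_1),x(a)]=x((t_1+1)^2a)$, so $X\subseteq[S,S]$ and $S$ is perfect. By Iwasawa's criterion, $S$ is simple.

Order the group of exponent vectors of Laurent monomials in the $t_i$ lexicographically. Let $v$ be the valuation on $\Omega$ which assigns to a polynomial its least exponent vector. Let $\kappa(a)\in W=\bigoplus_i\F_2e_i$ be $v(a)$ modulo $2$, and let the size of a vector in $W$ be its number of nonzero coordinates. The nonzero summands of $a_0^2+\sum_ia_i^2t_i$ have distinct values. Hence
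\begin{equation}\label{eq:one}
\|\kappa(a)\|\leq1\qquad\text{for }a\in V\setminus\{0\}.
\end{equation}

If $g\in Xh(b)$ or $g\in Xh(b)sX$, put $\psi(g)=\kappa(b)$. This is well defined, as $b^{-1}$ is the first nonzero entry in the bottom row of $g$. If $g$ or $g'$ lies in $XT$, then $\psi(gg')=\psi(g)+\psi(g')$. Otherwise, with the corresponding $b,b'$, we have
\[ gg'\in Xh(b)\,sx(a)s\,h(b')^{-1}X\qquad\text{for some }a\in V. \]
For $a=0$ this again gives $\psi(gg')=\psi(g)+\psi(g')$. For $a\neq0$, it follows from \eqref{eq:sl2} that $gg'\in Xh(ba^{-1}b')sX$. By \eqref{eq:one}, the defect of $\psi$ is at most $1$.

For $\tau=(i_1,\ldots,i_m)$, the element $z=h(t_{i_1})\cdots h(t_{i_m})$ satisfies $\|\psi(z)\|=O(\tau)$. This is unbounded, so Lemma \ref{lem:count}(1) finishes the proof.
\end{proof}

The argument rests on \eqref{eq:one}, which says that the entries of the root elements have very few colors. In $\EL_n(D)$ all colors occur. We therefore count pairs of colors instead. The next proposition, which is the main technical step, shows that this count passes from words in $x_1,\ldots,x_r$ to the whole generic algebra.

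\begin{proposition}\label{prop:phi}
Let $D$ be the generic algebra of $G$ over $k$, and let $U=\{a\in D^*:v(a)=0\}$. There is a homomorphism $\varphi\colon U\to\ext G$ which vanishes on $k^*$, is invariant under conjugation by $D^*$, and satisfies
\[ \varphi([a,b])=\kappa(a)\wedge\kappa(b)\qquad\text{for all }a,b\in D^*. \]
\end{proposition}
\begin{proof}
We start with the conjugation-invariant homomorphism
\[ \varphi\colon[\Phi,\Phi]\longrightarrow[\Phi,\Phi]/[\Phi,[\Phi,\Phi]]\cong\ext\Z^r\longrightarrow\ext G. \]
It sends a commutator of two elements to the wedge product of their images in $G$. So it vanishes on $[Q,Q]$ whenever the image of the subgroup $Q\leq\Phi$ in $G$ is cyclic. Taking $Q=N$, we get a $G$-invariant homomorphism $\varphi\colon M\to\ext G$.

\begin{claim}
Let $\sigma\in G$ have order $q$. If $m\in M$ and $m\,\sigma(m)\cdots\sigma^{q-1}(m)=1$, then $\varphi(m)=0$.
\end{claim}
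\begin{proof}[Proof of the claim]
Let $Q$ be the preimage of $\langle\sigma\rangle$ in $\Phi$. All the elements $\sigma^j(m)$ have the same image in $Q/[Q,Q]$, so this image is killed by $q$. But $Q$ is free, so $Q/[Q,Q]$ is torsion-free. Hence $m\in[Q,Q]/[N,N]$.
\end{proof}

The ring $k[M]$ is a Laurent polynomial ring. It is a unique factorization domain, with group of units $k^*\times M$. Extend $\varphi$ to the units by making it zero on $k^*$.

In each $G$-orbit of nonzero principal prime ideals choose one ideal, and a generator $f$ of it. The prime elements belonging to this orbit have the form $u\,g(f)$, where $u$ is a unit and $g\in G$. Define
\[ \varphi(u\,g(f))=\varphi(u). \]
To check that this is well defined, suppose that $u\,g(f)=u'g'(f)$. Put $\sigma=g'-g$. Then $\sigma(f)=u''f$, where $u''$ is the unit with $g(u'')=u/u'$. Let $q$ be the order of $\sigma$. From $\sigma^q(f)=f$ we get $u''\sigma(u'')\cdots\sigma^{q-1}(u'')=1$. The claim, applied to the $M$-component of $u''$, gives $\varphi(u'')=0$. Thus $\varphi(u)=\varphi(u')$.

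Now $\varphi$ is $G$-invariant on units and on prime elements, and $\varphi(uf')=\varphi(u)+\varphi(f')$ for each unit $u$ and each prime $f'$. By unique factorization, it extends to a $G$-invariant homomorphism on $E^*$. For $a\in U$ put $\varphi(a)=\varphi(\ini(a))$. This homomorphism is invariant under conjugation, since $D^*$ acts on the residue field through $G$.

Finally, let $a,b\in D^*$, and write $\ini(a)=e\pi$ and $\ini(b)=e'\pi'$, with $e,e'\in E^*$ and $\pi,\pi'\in\Pi$. The kernel of $\varphi|_{E^*}$ is normal in $E^*\Pi$, and $E^*$ is central modulo this kernel. Hence
\[ \varphi([a,b])=\varphi([e\pi,e'\pi'])=\varphi([\pi,\pi'])=\kappa(a)\wedge\kappa(b).\qedhere \]
\end{proof}

For the rest of this section, $G=\F_p^r$, with basis $e_i=\kappa(x_i)$, and $D$ is its generic algebra over $k$. We identify $W=\ext G$ with the alternating $r\times r$ matrices over $\F_p$, by $\alpha\wedge\beta=\alpha\beta^{\top}-\beta\alpha^{\top}$. The size of a matrix is its rank.

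Fix $n\geq2$. The matrices $h(a)$, placed in the upper left corner, lie in $\EL_n(D)$ by Whitehead's lemma. For a sequence $\tau=(i_1,\ldots,i_m)$ in $\{1,\ldots,r\}$, let $z_\tau$ be the image of $h(x_{i_1})\cdots h(x_{i_m})$ in $\PSL_n(D)$.

\begin{proposition}\label{prop:psi}
The formula $\psi(g)=\varphi(\Delta(g))$ defines a map $\PSL_n(D)\to W$ of defect at most $C_n$, with $\psi(g\,e_{12}(a))=\psi(g)$ for all $g$ and all $a\in D$. Moreover:
\begin{itemize}
\item[(1)] if $p=2$, then $\|\psi(z_\tau)\|$ differs from $O(\tau)$ by at most $1$;
\item[(2)] for any $p$, if $\tau=(1,2,\ldots,r)$, then $\|\psi(z_\tau)\|\geq r-1$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:det}, $\Delta$ maps $\EL_n(D)$ into $U$. By Proposition \ref{prop:phi}, $\varphi$ kills $-1$ and sends commutators to matrices of rank at most $2$. So Lemma \ref{lem:det} shows that $\psi$ has defect at most $C_n$ on $\EL_n(D)$. Right multiplication by $e_{12}(a)$ does not change $\Delta$.

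Let $\lambda\in F^*$ be a scalar which lies in $\EL_n(D)$. Elementary matrices have reduced norm $1$, so $\lambda$ is a root of unity. Hence so is its residue. As $E$ is purely transcendental over $k$, this residue lies in $k$, and $\varphi(\lambda)=0$. Since $\Delta(\lambda g)=\lambda^n\Delta(g)$, the map $\psi$ descends to $\PSL_n(D)$.

We have $\psi(z_\tau)=\varphi(x_{i_1}\cdots x_{i_m}x_{i_1}^{-1}\cdots x_{i_m}^{-1})$. The identity $axbx^{-1}=[a,x]\cdot x(ab)x^{-1}$ and induction on $m$ give
\[ \psi(z_\tau)=\sum_{j<l}e_{i_j}\wedge e_{i_l}. \]

$(1)$ Put $\sigma=\sum_je_{i_j}$. In characteristic $2$ the last matrix equals
\[ \sigma\sigma^{\top}+\sum_je_{i_j}e_{i_j}^{\top}. \]
The first term has rank at most $1$. The second is diagonal, and its rank is $O(\tau)$.

$(2)$ Here the entries are $1$ above the diagonal and $-1$ below it. The differences of consecutive rows are the $r-1$ independent vectors $e_j+e_{j+1}$.
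\end{proof}

For instance, let $n=p=2$. If $z_\tau$ is a product of $K\geq 1$ conjugates of matrices $e_{12}(a)$, then Lemma \ref{lem:count}(2) gives $O(\tau)\leq8K-3$. This is the counterpart in $\PSL_2(D)$ of the estimate quoted in the introduction.

\begin{theorem}\label{thm:group}
Let $k$ be a field, $p$ a prime and $r\geq2$. Let $D$ be the generic algebra of $\F_p^r$ over $k$, which has degree $p^r$. For every $n\geq2$, the simple group $S=\PSL_n(D)$ has the following properties.
\begin{itemize}
\item[(1)] The commutator width of $S$ is greater than $(r-1)/4C_n$.
\item[(2)] If $S$ is $N$-boundedly simple, then $N>(r-1)/2C_n$.
\item[(3)] Let $w$ be a nontrivial word of length $l$ whose exponent sums are divisible by $p$. Then some element of $S$ is not a product of fewer than $(r-1)/2lC_n$ values of $w^{\pm1}$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $z=z_\tau$ with $\tau=(1,\ldots,r)$. By Proposition \ref{prop:psi}, $\|\psi(z)\|\geq r-1$; in particular $z\neq 1$. Apply the three parts of Lemma \ref{lem:count}, with $X=\{e_{12}(1),e_{12}(-1)\}$ in the second.
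\end{proof}

\section{Additive commutators in division algebras}

Proposition \ref{prop:phi} shows that the colors of two commuting elements have zero wedge product. In this section we find an element which can be an additive commutator only if some subfield carries all the colors.

For a $G$-frame, a subgroup $H\leq G$ and $c\in E$, put $\Tr_H(c)=\sum_{g\in H}g(c)$.

\begin{definition}
An element $c\in E$ is \emph{tight} if $\Tr_G(c)=0$, while $\Tr_H(c)\neq0$ for every proper subgroup $H$ of $G$.
\end{definition}

Tight elements exist in every frame. Indeed, $\ker\Tr_H$ is an $E^G$-subspace of $E$ of codimension $[G:H]$. So for $H\neq G$ it is a proper subspace of $\ker\Tr_G$. The field $E^G$ is infinite, so finitely many proper subspaces cannot cover $\ker\Tr_G$.

\begin{proposition}\label{prop:orth}
Let $D$ be the algebra of a $G$-frame, and assume that no subfield of $D$ has value group $\Z^r$. Let $c\in E$ be tight. Then $\Trd(c)=0$, and
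\begin{itemize}
\item[(1)] every maximal subfield $K$ of $D$ contains an element $y$ with $\Trd(cy)\neq0$,
\item[(2)] $c$ is not an additive commutator in $D$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{eq:trd}, $\Trd(c)=\Tr_G(c)=0$.

$(1)$ Suppose that $\Trd(cy)=0$ for all $y\in K$. By Lemma \ref{lem:sub}, $\overline K=E^H$ for a subgroup $H\leq G$.

Take $y\in K$ of value $0$, with residue $\bar y$, and write $y=\sum_g\ell_gx_g$. The nonzero terms have distinct colors, and so distinct values. The term of least value must have color $0$. Hence $\ell_0$ has value $0$ and residue $\bar y$. By \eqref{eq:trd},
\[ 0=\Trd(cy)=\sum_{g\in G}g(c\ell_0). \]
Passing to residues, we get
\[ 0=\Tr_G(c\bar y)=\Tr_{\overline K/E^G}\big(\Tr_H(c)\,\bar y\big). \]
This holds for all $\bar y\in\overline K$. The extension $\overline K/E^G$ is separable, so its trace form is nondegenerate, and $\Tr_H(c)=0$. As $c$ is tight, $H=G$, that is $\overline K=E^G$. Now Lemma \ref{lem:sub} gives $\Gamma_K=\Z^r$, contrary to the assumption.

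$(2)$ Suppose that $c=ab-ba$, and let $K$ be a maximal subfield containing $a$. For $y\in K$ we have $cy=a(by)-(by)a$, so $\Trd(cy)=0$. This contradicts (1).
\end{proof}

\begin{theorem}\label{thm:add}
Let $k$ be a field and let $d$ be a positive integer which is not squarefree. There is a central division algebra $D$ of degree $d$ over a finitely generated extension of $k$, and an element $c\in D$ of reduced trace zero, such that $c\neq ab-ba$ for all $a,b\in D$.
\end{theorem}
\begin{proof}
Let $p$ be a prime with $p^2\mid d$. Let $D$ be the generic algebra of $G=\Z/p\times\Z/(d/p)$ over $k$, with $r=2$. Then $|G|=d$ and $\ext G\cong\Z/p$.

Suppose that a subfield $K$ has value group $\Z^2$. Then $\kappa(K^*)=G$. By Proposition \ref{prop:phi}, for all $a,b\in K^*$,
\[ \kappa(a)\wedge\kappa(b)=\varphi([a,b])=\varphi(1)=0. \]
So $\ext G=0$, which is false. Hence Proposition \ref{prop:orth} applies to any tight element $c$.
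\end{proof}

\begin{corollary}\label{cor:lie}
Suppose that $d$ is not squarefree and is not divisible by the characteristic of $k$. Over some finitely generated extension of $k$ there is a simple Lie algebra of dimension $d^2-1$ in which not every element is a bracket.
\end{corollary}
\begin{proof}
Take $D$ and $c$ from Theorem \ref{thm:add}. The Lie algebra $\ker\Trd$ contains $c$. It becomes $\mathfrak{sl}_d$ over a splitting field of $D$, so it is simple.
\end{proof}

The same element gives a multiplicative example in each of these degrees.

\begin{corollary}\label{cor:mult}
Let $D$ be as in the proof of Theorem \ref{thm:add}, and let $D'=D\otimes_FF(\pi)$, where $\pi$ is an indeterminate. Then some element of the commutator subgroup of $(D')^*$ is not a commutator in $(D')^*$.
\end{corollary}
\begin{proof}
We compute in $D((\pi))$, which contains $D'$. Let $c\in E$ be tight. By the normal basis theorem, $c=\sum_{g\in G}(g(c_g)-c_g)$ for some $c_g\in E$. Hence
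\[ z=\prod_{g\in G}[x_g,1+\pi c_g]\equiv1+\pi c\pmod{\pi^2}. \]
Suppose that $z=[a,b]$. After multiplying by powers of $\pi$, we may write $a=a_0+a_1\pi+\cdots$ and $b=b_0+b_1\pi+\cdots$, with $a_0,b_0\neq0$. Comparing coefficients in $ab=zba$, we find that $a_0b_0=b_0a_0$ and
\[ c\,b_0a_0=(a_1b_0-b_0a_1)+(a_0b_1-b_1a_0). \]
Let $K$ be a maximal subfield of $D$ containing $a_0$ and $b_0$. Then $\Trd(c\,b_0a_0y)=0$ for all $y\in K$. Since $b_0a_0K=K$, this contradicts Proposition \ref{prop:orth}(1).
\end{proof}

In degree $4$, a smaller frame yields a cyclic algebra over a rational function field.

\begin{theorem}\label{thm:four}
Let $k$ be a field containing a primitive fourth root of unity $i$, and let $F=k(a,b,s,t)$ be a rational function field in four variables. Let $D$ be the $F$-algebra generated by $x,y$ subject to
\[ x^4=a,\qquad y^4=b,\qquad xy=iyx. \]
Then $D$ is a division algebra. The element $c=sx^2+ty^2+st\,x^2y^2$ has reduced trace zero and is not an additive commutator.
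\end{theorem}
\begin{proof}
Let $E=k(\alpha,\beta)$, with the $k$-automorphisms
\[ \sigma\colon(\alpha,\beta)\mapsto(\alpha,-\beta),\qquad \rho\colon(\alpha,\beta)\mapsto(-\alpha,\beta). \]
Let $A=E[x^{\pm1},y^{\pm1}]$ be the iterated skew Laurent ring in which $x$ acts on $E$ as $\sigma$, $y$ acts as $\rho$, and $xy=iyx$. Since $x^2$ and $y^2$ commute, $A$ is a frame for $G=(\Z/2)^2$.

The elements $a=x^4$, $b=y^4$, $s=\alpha x^{-2}$ and $t=\beta y^{-2}$ are central and algebraically independent over $k$. They generate a subfield of index $4$ in $L=k(\alpha,\beta,x^2,y^2)$, which must therefore be $L^G$. So the algebra of this frame is $D$, and $c=\alpha+\beta+\alpha\beta$. We have $\Tr_G(c)=0$, and the traces of $c$ over the three subgroups of order $2$ are $2\alpha$, $2\beta$ and $2\alpha\beta$. As $k$ does not have characteristic $2$, the element $c$ is tight.

Suppose that some subfield has value group $\Z^2$. Taking initial terms of two of its elements, we get $e,f\in E^*$ such that $ex$ and $fy$ commute. This means that
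\[ i=\frac{\rho(e)}{e}\cdot\frac{f}{\sigma(f)}. \]
Apply the homomorphism $E^*\to k^*$ which sends a polynomial to its lexicographically leading coefficient. It fixes $i$ and sends both fractions to $\pm1$, which is a contradiction. The theorem now follows from Proposition \ref{prop:orth}.
\end{proof}

\end{document}
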